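\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof.]{\textbf{#1} }{\hfill$\blacksquare$\par}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\1{\mathbf 1}\def\eps{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\def\ls{\lesssim}\def\cS{\mathcal S}\def\cW{\mathcal W}\def\cY{\mathcal Y}

\begin{document}
\title{The height process of a spatial branching population with local competition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a branching random walk in dimension $d\le3$ in which a newborn is killed if its site is taken by an individual on its left in the genealogical order. We work on the scale at which this competition is felt. When $d=2,3$, this requires a divergent renormalization of the growth rate. We prove that the height process of the genealogical forest, the positions of the individuals and the local time converge jointly to a continuous limit, which does not depend on the dispersal kernel. We then establish a Ray--Knight theorem for that limit.
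\end{abstract}

\section{Introduction}

The genealogy of a population is encoded by its height process, which lists the generations of the individuals in depth-first order. For Galton--Watson forests the rescaled height process converges, see Aldous \cite{Al} and Duquesne and Le Gall \cite{DLG}, and a Ray--Knight theorem identifies the local time of the limit with a continuous state branching process. If the variance is finite and the individuals move in space, the limit is the Brownian snake, whose local time is super-Brownian motion, see Le Gall \cite{LG} and Janson and Marckert \cite{JM}.

Competition destroys the branching property. Le, Pardoux and Wakolbinger \cite{LePW} showed that the height process remains useful if each individual suffers only from those on its left. It then has a drift which is a function of its own local time. Jumps were included by Berestycki, Fittipaldi and Fontbona \cite{BFF} and by Li, Pardoux and Wakolbinger \cite{LiPW}. Dram\'e and Pardoux \cite{DrP}, which is our starting point, proved the convergence of the discrete height processes. These models have no space: an individual competes with the whole population on its left. The interacting tree comes from a L\'evy tree, by pruning or by a change of probability.

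When the competition is local, the density of the population should solve
\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+\theta_\infty u-\tfrac12u^2+\sqrt u\,\dot{\mathcal N},
\end{equation}
where $\dot{\mathcal N}$ is a white noise. For $d=1$, Mueller and Tribe \cite{MT} derived such an equation from the long range contact process. For $d\ge2$ super-Brownian motion has no density and $u^2$ has no meaning, see \cite[Section 1.5]{LPZ}. On the scale studied by Durrett and Perkins \cite{DuP}, the competition only shifts the growth rate. Van der Hofstad and Sakai \cite{HS} found Gaussian behaviour over $N$ generations whenever the range is $N^b$ with $b>(4-d)/(2d)$. Point interactions between two different populations were constructed by Evans and Perkins \cite{EP}, and ancestral lines in a supercritical equilibrium were studied in \cite{BCDG}. We know of no limit theorem for a height process in which a local competition persists, in any dimension.

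We prove such a theorem for $d=1,2,3$, at the borderline $b=(4-d)/(2d)$. The population is a spread-out oriented percolation, and its forest is the one produced by depth-first search. Our main results are Theorem \ref{main}, on the convergence of the height process, the positions and the local time, and the Ray--Knight Theorem \ref{RK}. For $d=2,3$ the growth rate $\theta_\infty$ has to be infinite, so that there is no fixed Brownian snake to prune, and no drift to which Girsanov's theorem could be applied. We identify the law of the limit without writing an equation for it; \eqref{spde} is only a guide. Unlike \cite{DrP}, we consider reproduction with finite variance only.

The proof rests on two observations. First, if the moments of two approximations agree at small times slightly beyond the first order, then they agree to all orders, once a single parameter has been adjusted. Second, the depth-first order of finitely many individuals is decided at a tight number of branch points, and the numerous microscopic loops of the cluster do not interfere with those points. We also borrow several ideas: the tree-graph bounds of Aizenman and Newman \cite{AN}, a bootstrap in the spirit of Brydges, Fr\"ohlich and Sokal \cite{BFS}, the operator formalism of the physics literature \cite{Doi,CS}, approximate duality as in Mytnik \cite{My}, the chaining argument of \cite{DIP}, and Poissonian sampling of the height process as in \cite{DLG,DrP}.

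Section 2 describes the model. Section 3 contains estimates which are uniform in the scaling parameter. Section 4 proves the joint convergence of several populations which live in the same percolation. Section 5 treats the height process. The classical tools are stated in the Appendix. We write $[x]$ for the integer part of a real number $x$, $|A|$ for the cardinality of a set $A$, and $\la\cdot,\cdot\ra$ for both the scalar product of $L^2$ and the integral of a function against a measure.

\section{The model and its height process}

\subsection{The population}
Let $d\in\{1,2,3\}$ and
\[\alpha=1-d/4,\qquad\gamma_0=\alpha+1/32 .\]
Let $\rho$ be an even, Riemann integrable probability density on $\R^d$, with compact support and identity covariance. For a large integer $N$, the sites, the times and the dispersal kernel are
\[V=N^{-2/d}\Z^d,\qquad\T=N^{-1}\Z_+,\qquad D(x)=\frac{\rho(\sqrt Nx)}{\sum_{y\in V}\rho(\sqrt Ny)} .\]
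The bonds from $(x,t)$ to $(y,t+1/N)$ are open independently, with probability $\lambda D(y-x)$. An arrow $\to$ denotes connection by an oriented open path. The population issued from $A\subset V$ is $\xi_t^A=\{y:A\times\{0\}\to(y,t)\}$. Thus each individual sends children along its open bonds and dies, and only one child survives on each site.

The mean $a(t)=\E|\xi_t^{\{0\}}|$ is continuous and strictly increasing in $\lambda$ for $t>0$. Moreover $a(t)\le\lambda^{Nt}$ and $a(1/N)=\lambda$. Hence there is a unique $\lambda_N\in(1,2]$ for which $\max_{t\le1}a(t)=2$. We always take
\begin{equation}\label{lambda}
\lambda=\lambda_Ne^{\theta/N},\qquad\theta\in\R\text{ fixed}.
\end{equation}
Each site is the centre of a cell of volume $N^{-2}$. Functions on $V^n$ are identified with functions on $(\R^d)^n$ which are constant on products of cells. A function on $\R^d$ is evaluated at a site through its average on the cell. The density of the population is $u_t=N\1_{\xi_t}$, so that each individual has mass $1/N$. For $f$ integrable with $0\le f\le N$, we write $\P_f$ when the sites are initially occupied independently, with probabilities $f(x)/N$. The choice $f=N\1_A$ gives a deterministic initial set.

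\subsection{The height process}\label{sec:H}
Fix $T>0$ and a continuous $f\ge0$ with compact support, $f\ne0$, and work under $\P_f$. Order $\xi_0$ uniformly at random. Do the same, independently, with the open bonds which leave each point. Open paths from $\xi_0$ are then ordered lexicographically. The ancestral line of an individual is the least path which leads to it. In other words, a contested site goes to the leftmost parent. This defines a plane forest, and
\begin{equation}\label{left}
\begin{gathered}
\text{the descendants of an initial segment $\Lambda$ of a generation}\\
\text{are exactly the points which can be reached from $\Lambda$.}
\end{gathered}
\end{equation}
Let $(t_i,y_i)$, $0\le i<N^2\zeta^N$, be the times and sites of the individuals born up to time $T$, in depth-first order. For $s<\zeta^N$ put $H^N_s=t_{[N^2s]}$ and $W^N_s=y_{[N^2s]}$, and let both vanish for $s\ge\zeta^N$. The local time is the measure
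\[L^N_s(t)=\frac1N\sum_{i<N^2(s\wedge\zeta^N)}\1_{\{t_i=[Nt]/N\}}\,\delta_{y_i},\qquad s\ge0,\ 0\le t\le T .\]

We shall often explore the population from left to right, in the following sense. List the sites as $x_1,x_2,\dots$, and let $\cW_i$ be the set of points reached from the occupied sites among $x_1,\dots,x_i$. If $x_i$ is occupied, $\cW_i\setminus\cW_{i-1}$ consists of the points reached from $x_i$ by paths which avoid $\cW_{i-1}$. Keep the bonds which leave these points, and resample all the others. This embeds $\cW_i\setminus\cW_{i-1}$ in a copy of the full cluster of $x_i$, independent of the previous steps. In particular $|\xi^A_t|$ is dominated by a sum of $|A|$ independent copies of $|\xi_t^{\{0\}}|$.

\subsection{Conventions}
Times are bounded by an arbitrary fixed constant, and are rounded down to $\T$ when necessary. The constants implied by $\ls$ and $O(\cdot)$ do not depend on $N$ (large), on the times or on the sites. Kernels are identified with integral operators, and $\|\cdot\|$ is the operator norm between $L^2$ spaces. Let $p_t$ be the heat kernel of $\frac12\Delta$, and
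\[\tau_t(x)=N^2\P\big((0,0)\to(x,t)\big),\qquad p^N_t=N^2D^{*Nt},\qquad q_t(x)=t^{-d/2}e^{-|x|^2/(Kt)} .\]
Here $x\in V$, $q_0=\tau_0$, and $K$ will be chosen in Proposition \ref{gauss}. We have $\int\tau_t=a(t)$, $\int q_t\ls1$, $q_s*q_t\ls q_{s+t}$, and $\|q_tf\|_\infty\ls\|p_tf\|_\infty$ for $f\ge0$, $t>0$. For $f\ge0$ and $0<\kappa\le1/2$ put
\[|f|_\kappa=\la f,1\ra+\sup_{1/N\le s\le1}s^{1-\kappa}\|p_sf\|_\infty,\qquad[f]_t=\frac1N\sum_{0<s\le t}\|p_sf\|_\infty\ls t^\kappa|f|_\kappa .\]
For a measure, $|\mu|_\kappa$ is defined with the supremum over $0<s\le1$. Let $\mathcal M$ be the set of measures for which $|\mu|_\kappa<\infty$ for some $\kappa$. Finally, $\chi_\ell$ denotes multiplication by the indicator that two of the $n$ arguments are within distance $\ell$. By Schur's test,
\begin{equation}\label{chi}
\|\chi_\ell\,p_s^{\otimes n}\|\ls(\ell^2/s)^{d/4}.
\end{equation}

\section{Estimates on the population}

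\subsection{Tree diagrams}
Let $x=(x_1,\dots,x_m)$ and $y=(y_1,\dots,y_n)$ be lists of distinct sites, placed at times $0$ and $t>0$. We call them the lower and upper terminals. Let $\Gamma(x,y)$ be the bipartite graph in which $i$ and $j$ are adjacent when $x_i\to y_j$. We write $x\rightleftarrows y$ if it has no isolated vertex, and we set
\[\Theta^{m,n}_t(x;y)=N^{m+n}\P(x\rightleftarrows y).\]
This kernel is $0$ on lists with a repetition. By time reversal, $\Theta_t^{n,m}$ is the adjoint of $\Theta^{m,n}_t$.

A \emph{diagram} is built by operations of two kinds, which use each terminal once:
\begin{itemize}
\item[(a)] join a new lower terminal to a new upper terminal by a line;
\item[(b)] cut an existing line at a vertex $(z,s)$, possibly at one of its ends, and join that vertex to a new terminal by a line of positive duration, called a leg.
\end{itemize}
Its weight is the product of the kernels $\tau$ of its lines, each vertex being integrated with respect to $N^{-1}\sum_s\int dz$. Let $G^{m,n,k}_t(x;y)$ be the total weight of the finitely many diagrams with $k\ge1$ operations (a). They have $m+n-2k$ vertices.

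Take a list of open paths whose ends cover all the terminals, and process them in turn. A path which does not meet what has already been drawn is drawn entirely. Of any other path, draw the part before its first visit to the drawing if its starting point is new, and the part after its last visit if its end point is new. The pieces have no bond in common, so the BK inequality gives
\begin{gather}
\Theta_t^{m,n}\le\sum_kG_t^{m,n,k},\label{tg1}\\
N^{m+n}\P(x\rightleftarrows y,\text{ some $y_j$ is reached from two of the $x_i$})\le\sum_{k<m}G_t^{m,n,k}(x;y),\label{tg2}\\
N^n\P_f(y_1,\dots,y_n\in\xi_t)\le\sum_{k\le n}\int f^{\otimes k}(x)\,G_t^{k,n,k}(x;y)\,dx.\label{tg3}
\end{gather}
For \eqref{tg2}, begin the list with the two paths to $y_j$. For \eqref{tg3}, draw no lower leg.

\begin{lemma}\label{diag}
Assume that $\tau_s\ls q_s$ for $s\le t$. Then for $f,g\ge0$ and $0<r,s\le t$,
\begin{gather}
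\|G_t^{m,n,k}\|\ls t^{\alpha(m+n-2k)},\qquad\|\Theta_t^{m,n}\|\ls t^{\alpha|m-n|},\label{op}\\
\la f^{\otimes m},G_t^{m,n,k}g^{\otimes n}\ra\ls\la f,q_tg\ra^k[f]_t^{m-k}[g]_t^{n-k},\label{fg}\\
0\le\tau_r*\tau_s-\tau_{r+s}\le\Theta^{1,2}_r\Theta^{2,1}_s\ls(rs)^\alpha q_{r+s}.\label{loop}
\end{gather}
If $m+n>2k$, $\ell>0$ is fixed and $N$ is large, then $\|(1-\chi_\ell)G_t^{m,n,k}(1-\chi_\ell)\|\ls e^{-c\ell^2/t}$.
\end{lemma}
\begin{proof}
Replace $\tau$ by $q$ and undo the operations in reverse order. A leg of duration $s$ is at most $s^{-d/2}$. Its integral over the terminal is $\ls1$, and its integral against $f$ is $\ls\|p_sf\|_\infty$. Once the leg is removed, integrating its vertex restores the line which was cut. This gives \eqref{fg}. For fixed times of the vertices, it also shows that $\sup_x\int dy$ is bounded by the product of the factors $s^{-d/2}$ over the lower legs, and $\sup_y\int dx$ by the same product over the upper legs. Schur's test and $N^{-1}\sum_{0<s\le t}s^{-d/4}\ls t^\alpha$ give \eqref{op}.

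Let $Z$ be the number of sites at time $r$ which lie on an open path from $(0,0)$ to $(y,r+s)$. Then
\[N^2\E Z=\tau_r*\tau_s(y),\quad N^2\P(Z\ge1)=\tau_{r+s}(y),\quad N^2\E Z(Z-1)=\Theta_r^{1,2}\Theta_s^{2,1}(0;y).\]
By \eqref{tg1}, the last kernel is bounded by a constant times
\[N^{-2}\sum_{0<r'\le r}\sum_{0<s'\le s}q_{r-r'}*(q_{r'+s'})^2*q_{s-s'}\ls q_{r+s}\,N^{-2}\sum_{r',s'}(r's')^{-d/4}.\]
This proves \eqref{loop}. Finally, a diagram with a vertex connects two terminals of the same side. If these are $\ell$ apart, some line has a displacement of order $\ell$. On that line $q$ is at most $e^{-c\ell^2/t}$ times the same kernel with $K$ doubled, and \eqref{op} applies.
\end{proof}

\subsection{The mean density}
We add a superscript when $\theta$ varies. Let $\Delta\ge0$. Keeping each open bond with probability $e^{-\Delta/N}$ lowers $\theta$ by $\Delta$. Therefore
\begin{equation}\label{thin}
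e^{-\Delta t}\tau_t^{\theta+\Delta}\le\tau^\theta_t\le\tau_t^{\theta+\Delta}.
\end{equation}

\begin{proposition}\label{gauss}
For a suitable $K$, we have $\tau_t\ls q_t$ and $|a(t)-1|+\|\tau_t-p^N_t\|\ls t^{\gamma_0}$.
\end{proposition}
\begin{proof}
By \eqref{thin} we may take $\theta=0$, so that $a\le2$ on $[0,1]$. Let $t_*\le1$ be the first time at which $a=2$. For $0<s\le t_*$, write $t_*=js+r$ with $r<s$. Submultiplicativity gives $2\le a(s)^ja(r)$, so $a(s)\ge1$. Put $\pi_t=\tau_t/a(t)$ and $M_t(z)=\int e^{z\cdot x}\pi_t(x)dx$. Let $K_1=8(C_0+1)$, with $C_0$ as in \eqref{rw}. We show by induction that for some small $t_0\le1/2$ and all $0<t\le t_0\wedge t_*$,
\begin{equation}\label{boot}
\|\tau_t\|_\infty\le K_1t^{-d/2},\qquad M_t(z)\le e^{K_1t|z|^2}\quad\text{for real $z$ with }t|z|^2\le1 .
\end{equation}
For $t=1/N$ this follows from \eqref{rw}, without the restriction on $z$.

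{\sc Step 1}. Suppose that \eqref{boot} holds up to time $s$. Given a real $z$, cut $[0,s]$ into at most $1+2s|z|^2$ pieces, each of length $1/N$ or of length at most $|z|^{-2}$. This gives $\int e^{z\cdot x}\tau_s\le2e^{(K_1+2)s|z|^2}$, so $\tau_s$ has Gaussian tails. For $s\ge2/N$, split $s=s_1+s_2$ as evenly as possible. Then
\[\tau_s(x)\le\|\tau_{s_1}\|_\infty\int_{|y|\ge|x|/2}\tau_{s_2}+\|\tau_{s_2}\|_\infty\int_{|y|\ge|x|/2}\tau_{s_1}.\]
Hence $\tau_s\ls q_s$, which is also clear for $s=1/N$. Here and in Step 2, $K$ and all the constants depend only on $\rho$, and not on $t_0$.

{\sc Step 2}. Suppose that \eqref{boot} holds before time $t$. For $2/N\le r\le t$, split $r=r_1+r_2$ as above. The function $\pi_r-\pi_{r_1}*\pi_{r_2}$ is even and has integral zero. By \eqref{loop} it is $O(r^{2\alpha}q_r)$. So, for $z$ purely imaginary, or real with $r|z|^2\le1$,
\begin{equation}\label{split}
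|M_r(z)-M_{r_1}(z)M_{r_2}(z)|\le Cr^{2\alpha}(1\wedge r|z|^2).
\end{equation}
Split $t$ repeatedly, down to pieces of length $1/N$. There are fewer than $Nt$ splittings, and the sum of $r^{1+2\alpha}$ over them is $\ls t^{1+2\alpha}$. Since $M_r\ge1$ for real $z$, we get $\log M_t(z)\le(C_0+Ct^{2\alpha})t|z|^2$. This is the second part of \eqref{boot}.

Let $e_t=\hat\pi_t-\hat D^{Nt}$ on the dual torus of $V$. In the same way,
\[|e_t(k)|\le Ct^{2\alpha}\cdot t(N\wedge|k|^2).\]
By \eqref{rw} there is $C_1\ge2$ such that $|\hat D(k)|^{Nt/3}\le1/8$ when $t(N\wedge|k|^2)\ge C_1$. For those $k$, \eqref{split} gives
\[|e_t|\le|e_{t_1}||e_{t_2}|+(|e_{t_1}|+|e_{t_2}|)/8+Ct^{2\alpha}.\]
If $CC_1t_0^{2\alpha}\le1/4$, these two bounds yield inductively
\begin{equation}\label{et}
\|e_r\|_\infty\le CC_1r^{2\alpha},\qquad r\le t.
\end{equation}
For $t\ge3/N$, split $t$ into three nearly equal parts, so that $\tau_t\le8\,\pi_{t_1}*\pi_{t_2}*\pi_{t_3}$. Replace the factors by $p^N_{t_i}$, one at a time. All the factors have $L^2$ norm $\ls t^{-d/4}$. Fourier inversion and \eqref{et} then give $\|\tau_t\|_\infty\le8(C_0+Ct^{2\alpha})t^{-d/2}$. For $t=2/N$ we use $\tau_t\le4p^N_t$. This closes the induction.

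{\sc Step 3}. If $t_*\le t_0$, \eqref{loop} would give $a(2t_*)\ge4-Ct_0^{2\alpha}>2$. Hence $t_*>t_0$. For $2t\le t_0$, \eqref{loop} gives
\[0\le a(t)-1\le\tfrac12(a(2t)-1)+Ct^{2\alpha}.\]
Iterating, $a(t)-1\ls t^{\gamma_0}$, because $\gamma_0<1\wedge2\alpha$. Together with \eqref{et}, this proves the result up to time $t_0$. Submultiplicativity extends it to bounded times.
\end{proof}

\begin{lemma}\label{shift}
For bounded $\theta$ and $\Delta\ge0$, and for $s\le t$,
\[e^{-\Delta t}a^{\theta+\Delta}(t)\le a^\theta(t)\le e^{-\Delta s}a^{\theta+\Delta}(t)+C\Delta s^{1+\alpha}.\]
\end{lemma}
\begin{proof}
The first inequality is \eqref{thin}. Suppose that $(0,0)\to(y,t)$ for the parameter $\theta+\Delta$. Let $n_y$ be the number of steps, among the first $Ns$, at which no bond is common to all the connecting paths. The connection survives the thinning with probability at most $e^{-\Delta(s-n_y/N)}\le e^{-\Delta s}+\Delta n_y/N$. At one end of each such step, the connecting paths occupy at least two sites. By the proof of \eqref{loop}, $\sum_y\E[n_y;(0,0)\to(y,t)]\ls Ns\cdot s^\alpha$.
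\end{proof}

\subsection{Moments and concentration}
\begin{lemma}\label{mom}
Let $g\ge0$ be bounded, $I=\la f,q_tg\ra$ and $b=[g]_t+\|g\|_\infty/N$. For each integer $p\ge2$,
\begin{gather}
\E_f\la u_t,g\ra^p\ls I(I+b)^{p-1},\label{m1}\\
\big\|\la u_t,g\ra-\la f,\tau_tg\ra\big\|_{L^p(\P_f)}\ls\sqrt{Ib}+b+[f]_t(I+b),\label{m2}\\
\E_f|u_t|_{\kappa/2}^p\ls(1+|f|_\kappa)^p.\label{m3}
\end{gather}
Moreover $\|\E_fu_t^{\otimes p}\|_2$ is bounded in terms of $|f|_\kappa$ and $\|q_tf\|_\infty$.
\end{lemma}
\begin{proof}
For \eqref{m1}, expand the power. Each repetition of a site costs $\|g\|_\infty/N$, and distinct sites are handled by \eqref{tg3} and \eqref{fg}.

For \eqref{m2}, explore from left to right. Let $\eta_i$ be the contribution of $\cW_i\setminus\cW_{i-1}$ to $\la u_t,g\ra$, and let $\bar\eta_i$ be its conditional mean given the previous steps. By \eqref{m1} for a single ancestor, its conditional $p$-th moment is $\ls N^{-2}f(x_i)q_tg(x_i)b^{p-1}$. These bounds sum to $Ib^{p-1}$. Rosenthal's inequality thus bounds $\sum_i(\eta_i-\bar\eta_i)$ in $L^p$ by $C(\sqrt{Ib}+b)$. A point of the full cluster of $x_i$ is lost only if it is reached through a point of $\cW_{i-1}$. Summing over that point and over $i$,
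\[0\le\la f,\tau_tg\ra-\sum_i\bar\eta_i\le\frac1N\sum_{0<s\le t}\la u_s,\tau_sf\cdot\tau_{t-s}g\ra .\]
By Minkowski's inequality and \eqref{m1}, the right side has $L^p$ norm $\ls[f]_t(I+b)$.

Now apply \eqref{m1} to $g=p_r(\cdot-z)$, with $1/N\le r\le1$. Here $b\ls r^{-1/2}$ and $I\ls r^{\kappa-1}|f|_\kappa$. Integrating over $z$,
\[\E_f\|p_ru_t\|_p^p\ls(1+|f|_\kappa)^pr^{(\kappa-1)p}.\]
Since $\|p_{2r}u_t\|_\infty\ls r^{-d/(2p)}\|p_ru_t\|_p$, we obtain \eqref{m3} by taking $p$ large and summing over dyadic $r$. Finally, if $\tilde u$ is an independent copy of $u$, then $\|\E_fu_t^{\otimes p}\|_2^2=\E\la u_t,\tilde u_t\ra^p$. We apply \eqref{m1} with $g=\tilde u_t\le N$, and then \eqref{m3}.
\end{proof}

Let $\varphi\ge0$ be bounded and Lipschitz. Then $\|\tau_t\varphi-\varphi\|_\infty\ls t^{1/4}$ for $t\ge1/N$. So \eqref{m2} gives, for $\kappa\le1/4$,
\begin{equation}\label{holder}
\|\la u_t,\varphi\ra-\la f,\varphi\ra\|_{L^p(\P_f)}\ls(1+|f|_\kappa)^2\,t^\kappa .
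\end{equation}
We also note that Bonferroni's inequalities and \eqref{fg} give
\begin{equation}\label{mean}
\E_f\la u_t,1\ra=a(t)\la f,1\ra-\tfrac12\la f^{\otimes2},\Theta_t^{2,1}1\ra+O\big(t^2\|f\|_\infty^2\la f,1\ra\big),
\end{equation}
and that the middle term is $O(t\|f\|_\infty\la f,1\ra)$.

\subsection{Branching and survival}
For a family of convolution kernels $k_s$, put
\[Y_t[k](x;y,y')=\frac1N\sum_{0<s\le t}\int k_{t-s}(z-x)k_s(y-z)k_s(y'-z)\,dz .\]
Let $Z_t=|\xi_t^{\{0\}}|$ and $w(t)=N^{-1}\E Z_t(Z_t-1)=\int\Theta_t^{1,2}(0;y,y')\,dy\,dy'$. By \eqref{m1}, $\E Z_t^p\ls(Nt)^{p-1}$ for $t>0$.

\begin{lemma}\label{three}
We have $|w(t)-t|\ls t^{1+\alpha}$ and $\|\Theta^{1,2}_t-Y_t[p^N]\|\ls t^{\gamma_0}$.
\end{lemma}
\begin{proof}
The BK inequality gives $\Theta_t^{1,2}\le Y_t[\tau]$, and the integral of $Y_t[\tau]$ over $(y,y')$ is $t+O(t^{1+\alpha})$. For the lower bound on $w$, split $t=r+s$ evenly. Then $Z_t\le Z'$, where $Z'$ is a sum of $Z_r$ independent copies of $Z_s$. By \eqref{loop}, $\E(Z'-Z_t)\ls t^{2\alpha}$. Hence
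\[\E[Z'(Z'-1)-Z_t(Z_t-1)]\le2(\E Z'^3)^{1/2}\big(\E(Z'-Z_t)\big)^{1/2}\ls Nt^{1+\alpha}.\]
Since $\E Z'(Z'-1)=N(a(r)w(s)+w(r)a(s)^2)$, we get $w(t)\ge w(r)+w(s)-Ct^{1+\alpha}$. Also $Nw(1/N)=\lambda^2(1-\sum D^2)=1+O(N^{-\alpha})$. Repeated splitting proves the first assertion.

The kernel $Y_t[\tau]-\Theta_t^{1,2}$ therefore lies between $0$ and $Y_t[\tau]$, and its integral over $(y,y')$ is $\ls t^{1+\alpha}$. The terms $s\le\eta$ of $Y_t[\tau]$ have norm $\ls\eta^\alpha$. The other terms have an integral over $x$ which is $\ls t\eta^{-d/2}$. By Schur's test,
\[\|Y_t[\tau]-\Theta_t^{1,2}\|\ls\eta^\alpha+t^{1+\alpha/2}\eta^{-d/4}.\]
For $\eta=t^{1+\alpha/2}$ this is $\ls t^{\alpha+\alpha^2/2}\ls t^{\gamma_0}$. Finally, by the Cauchy--Schwarz inequality, a kernel $k(y-z)k'(y'-z)$ has operator norm at most $\|k\|\,\|k'\|_2$. So replacing the three factors $\tau$ by $p^N$, one at a time, costs $O(t^{\alpha+\gamma_0})$.
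\end{proof}

\begin{corollary}\label{ren}
There is $t_1>0$ such that for $1/N\le t\le t_1$, $a(t)-1$ is of exact order $t\log(1/t)$ if $d=2$, and $\sqrt t$ if $d=3$. In particular the growth rate $N(\lambda-1)$ is of order $\log N$ if $d=2$, and $\sqrt N$ if $d=3$.
\end{corollary}
\begin{proof}
Bonferroni's inequalities and \eqref{op} give $\tau_{2s}=\tau_s*\tau_s-\frac12\Theta_s^{1,2}\Theta_s^{2,1}+O(s^{4\alpha})$ in norm. These are convolution operators on $V$. Take their Fourier transforms at $0$ and use Lemma \ref{three}. For small $s$ we obtain
\[\log a(2s)=2\log a(s)-\frac1{2N^2}\sum_{0<r,r'\le s}\|p^N_{r+r'}\|_2^2+O(s^{2\alpha+1/32}).\]
The subtracted term is of exact order $s^{2\alpha}$. Divide by $2s$, and sum over $s=t,2t,4t,\dots$ up to a small constant.
\end{proof}

\begin{lemma}\label{surv}
The survival probability $Q_t=\P(Z_t>0)$ satisfies $Q_t\ls1/(Nt)$.
\end{lemma}
\begin{proof}
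Domination by independent clusters and Bonferroni's inequality give
\[Q_{t+h}\le1-\E(1-Q_t)^{Z_h}\le a(h)Q_t-\tfrac12Nw(h)Q_t^2+C(Nh)^2Q_t^3 .\]
Fix a small $c>0$. Since $Z_{1/N}$ converges to a Poisson variable of mean $1$, the first inequality shows that $Q_{n/N}\le c$ for some fixed $n$ and all large $N$. If $C'/N\le Q_t\le c$, with $C'$ large, take $h=[c/Q_t]/N$. Then
\[Q_{t+h}\le Q_t(1+Ch^\alpha-c/8+Cc^2)\le(1-c/16)Q_t .\]
Iterate from time $n/N$. This produces times $s_j$ along which $Q$ decreases geometrically, so that $s_{j+1}\ls1/(NQ_{s_j})$. The result follows as long as $Q_t\ge C'/N$, and it is clear afterwards.
\end{proof}

\section{Convergence of coupled populations}

The law of a single population does not tell us who descends from whom. We therefore run $J\ge1$ populations in the same percolation. The \emph{colour} of an occupied site is the nonempty set $c\subset\{1,\dots,J\}$ of the populations which contain it. Let $u_t=(u_t^c)_c$, where $u^c_t$ is the density of the sites of colour $c$. For $f=(f^c)_c$ with $\sum_cf^c\le N$, the sites are independent at time $0$ under $\P_f$, and $x$ has colour $c$ with probability $f^c(x)/N$. In norms and upper bounds, $f$ stands for $\sum_cf^c$. A sequence $f_N$ is \emph{admissible with limit} $\mu$ if $f_N^c(x)dx\to\mu^c$ weakly for all $c$, and $\sup_N|f_N|_\kappa<\infty$ for some $\kappa$. This section is devoted to the proof of the following result.

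\begin{proposition}\label{pop}
If $f_N$ is admissible with limit $\mu$, the finite dimensional distributions of the measure valued process $(u_t)$ under $\P_{f_N}$ converge. The limit depends only on $\theta$ and $\mu$. For $J=1$ it is a Markov process $X$ on $\mathcal M$, whose law we denote by $\mathbf P^\theta_\mu$.
\end{proposition}

\subsection{An expansion of the moments}
Operators now act on symmetric functions of coloured points. Let $u^{(n)}$ be the restriction of $u^{\otimes n}$ to lists of distinct sites. Let $x$ and $y$ be lists of $m$ and $n$ distinct coloured sites. For $A\subset x$, let $F(A)$ be the indicator that the population issued from $A$ gives each $y_j$ its prescribed colour at time $t$. Put
\[U_t^{m,n}(x;y)=\frac{N^{m+n}}{m!}\,\E\sum_{A\subset x}(-1)^{m-|A|}F(A),\]
and let $U^{m,n}_t=0$ on lists with a repetition. The alternating sum depends only on the colours and on $\Gamma(x,y)$. It vanishes unless $x\rightleftarrows y$. Hence $|U_t^{m,n}|\ls\Theta_t^{m,n}$. Note that $U_t^{1,1}$ acts as $\tau_t$ on each colour.

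\begin{lemma}\label{trunc}
For fixed $m,n,M\ge1$ we have the pointwise bounds
\begin{gather}
\Big|\E_fu_t^{(n)}-\sum_{k\le M}f^{\otimes k}U_t^{k,n}\Big|\ls\sum_{k=M+1}^{M+1+n}f^{\otimes k}\Theta_t^{k,n},\label{tr1}\\
\Big|U^{m,n}_{s+t}-\sum_{k\le M}U_s^{m,k}U_t^{k,n}\Big|\ls\sum_{k=M+1}^{M+1+m+n}\Theta_s^{m,k}\Theta_t^{k,n}.\label{tr2}
\end{gather}
\end{lemma}
\begin{proof}
Fix the bonds and a coloured initial set $A$. Let $A_y$ be the set of its points which lead to $y$. By M\"obius inversion, $F(A)$ is the sum over $x\subset A_y$ of the above alternating sums, each of which is bounded by $2^{|x|}$. Keep only the terms with $|x|\le M$. The error vanishes unless $|A_y|>M$ and $A_y\rightleftarrows y$, and it is then $\ls\binom{|A_y|}{M+1}$. In that case each subset of $A_y$ of size $M+1$ can be completed, with at most $n$ points, into a subset $x\rightleftarrows y$. Taking expectations gives \eqref{tr1}.

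For \eqref{tr2}, apply the same truncation at time $s$ to the population issued from each $A\subset x$, and form the alternating sum over $A$. The total error vanishes unless $x\rightleftarrows y$. It is bounded by a constant times the number of sets of $M+1$ sites at time $s$ which lie on paths from $x$ to $y$. Each such set can be completed, with at most $m+n$ sites, into a set $z$ such that $x\rightleftarrows z\rightleftarrows y$.
\end{proof}

Put $E_t^{m,n}=U_t^{m,n}-\1_{\{m=n\}}\tau_t^{\otimes n}$.

\begin{lemma}\label{first}
There are operators $\bar U_t^{m,n}$, independent of $N$, $\rho$ and $\theta$, with $\bar U^{n,n}_t=p_t^{\otimes n}$, such that the following holds whenever $t_N\to t>0$:
\begin{gather}
\limsup_N\|U^{m,n}_{t_N}-\bar U^{m,n}_t\|\ls t^{\gamma_0},\qquad
\limsup_N\|(1-\chi_\ell)E^{m,n}_{t}(1-\chi_\ell)\|\ls e^{-c\ell^2/t},\label{f1}\\
\lim_N\|U^{m,n}_{t_N}-U^{m,n}_t\|=0,\qquad\lim_{\delta\to0}\limsup_N\|(1-p_\delta^{\otimes m})U_t^{m,n}\|=0 .\label{f2}
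\end{gather}
\end{lemma}
\begin{proof}
The kernel $U^{m,n}_t$ is a fixed linear combination of the kernels $N^{m+n}\P(\Gamma(x,y)=\Gamma)$, where $\Gamma$ has no isolated vertex. Suppose that $m\le n$. If $\Gamma$ is not the graph of a map $\sigma$ from the upper terminals onto the lower ones, its kernel is bounded by \eqref{tg2}.

If it is such a graph, consider the events $B_i=\{x_i\to y_j\text{ for all }j\in\sigma^{-1}(i)\}$. When $\Gamma(x,y)=\Gamma$ they occur disjointly. When they all occur and $\Gamma(x,y)\ne\Gamma$, the event in \eqref{tg2} occurs. By the BK and Harris inequalities, the kernel equals $N^{m+n}\prod_i\P(B_i)$, up to an error bounded by \eqref{tg2}. For $m>n$ we reverse time. All the errors are diagrams with at least two vertices, so they have norm $\ls t^{2\alpha}$. For $m=n$ the main terms add up to $\tau_t^{\otimes n}$ on distinct sites. The second part of \eqref{f1} now follows from Lemma \ref{diag}.

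For $|m-n|\ge2$ take $\bar U=0$. For $|m-n|\le1$, the main terms are tensor products of kernels $\tau_t$ and of at most one kernel $\Theta_t^{1,2}$ or $\Theta_t^{2,1}$. By Proposition \ref{gauss} and Lemma \ref{three}, they may be replaced by $p_t^N$ and $Y_t[p^N]$ (or its adjoint) at a cost $O(t^{\gamma_0})$. The terms of $Y_t$ with $s\notin[\eta,t-\eta]$ have norm $\ls\eta^\alpha$. So $p^N_t$ and $Y_t[p^N]$ converge in norm to their continuous analogues, by the local limit theorem and Schur's test. By \eqref{chi}, the restriction to distinct sites disappears in the limit. This proves \eqref{f1}.

Finally \eqref{tr2}, \eqref{op} and \eqref{f1} give $\limsup_N\|U^{m,n}_{t_N}-p_\eta^{\otimes m}U^{m,n}_{t-\eta}\|\ls\eta^\alpha$ for $0<\eta<t$. Both parts of \eqref{f2} follow.
\end{proof}

\subsection{Comparison of two approximations}
Let $\cS$ consist of a kernel $\rho$, a parameter $\theta$ and a sequence $N_j\to\infty$. We call $\cS$ \emph{regular} if along it $a$ converges uniformly on $[0,1]$ to some $\bar a$, and $\tau_h(x)dx$ converges weakly to some $\bar\tau_h(x)dx$ for each $h=2^{-i}$. We have $\tau_h\ls q_h$, and $|a(t+s)-a(t)|\ls s^\alpha$ by \eqref{loop}. So every sequence has a regular subsequence. By \eqref{f2}, $\tau_h\to\bar\tau_h$ in operator norm. The objects attached to a second regular sequence $\cS'$ carry a prime.

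\begin{proposition}\label{rigid}
For two regular sequences, the limit
\[\vartheta=\lim_{h=2^{-i}\to0}h^{-1}\big(\log\bar a(h)-\log\bar a'(h)\big)\]
exists in $\R$. If $\vartheta=0$, the following holds for every $\gamma>0$:
\begin{equation}\label{order}
\limsup_j\|U_h^{m,n}-U_h'^{m,n}\|\le C_{m,n,\gamma}\,h^\gamma\qquad\text{for all $m,n$ and all }h=2^{-i}.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{first}, \eqref{order} holds for $\gamma=\gamma_0$. We assume it for some $\gamma\ge\gamma_0$ and improve the exponent. All norms are understood after taking $\limsup_j$. By \eqref{f2}, the rounding of times has no effect.

{\sc Step 1}. By \eqref{tr2}, $\tau_{2h}-\tau_h*\tau_h$ equals $\sum_{k=2}^MU_h^{1,k}U_h^{k,1}$, up to a power of $h$ as high as we wish. Each factor is $O(h^\alpha)$. So this operator is $O(h^{2\alpha})$, and it differs from its primed version by $O(h^{\gamma+\alpha})$. Take Fourier transforms at $0$ in the limit. With $r(h)=\log\bar a(h)-\log\bar a'(h)$, we find that for small $h$
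\[\Big|\frac{r(2h)}{2h}-\frac{r(h)}h\Big|\ls h^{\gamma+\alpha-1}.\]
If $\gamma+\alpha>1$, this shows that $\vartheta$ exists. If $\gamma+\alpha\le1$, or if $\vartheta=0$, it gives
\begin{equation}\label{mass}
|\bar a(h)-\bar a'(h)|\ls h^{\gamma+\alpha}\log(1/h).
\end{equation}
It therefore suffices to show that \eqref{mass} improves $\gamma$ by a fixed amount.

{\sc Step 2}. Let $t=2^{-i}$ be small. Let $\nu$ be the power of $2$ in $[t^{-\alpha/2},2t^{-\alpha/2})$, and put $h=t/\nu$. The operators $\sum_{k\le M}U_{lh}^{m,k}U'^{k,n}_{t-lh}$, $0\le l\le\nu$, lead from $U'^{m,n}_t$ to $U^{m,n}_t$; here $U_0$ and $U'_0$ are the identity. Expand each increment by \eqref{tr2}, with $M$ so large that the remainders sum to $O(t^{\gamma+1})$. The $l$-th increment becomes
\[\sum_{k,k'\le M}U_{lh}^{m,k}\big(U_h^{k,k'}-U_h'^{k,k'}\big)U'^{k',n}_{t-h-lh}.\]
Up to $O(t^\alpha)$, each outer factor is a heat operator if its two indices agree, and is zero otherwise. Hence
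\begin{equation}\label{tele}
U_t^{m,n}-U_t'^{m,n}=\sum_{l<\nu}p_{lh}^{\otimes m}\big(U_h^{m,n}-U_h'^{m,n}\big)p_{t-h-lh}^{\otimes n}+O(\nu t^\alpha h^\gamma+t^{\gamma+1}).
\end{equation}

{\sc Step 3}. Let $\ell=\sqrt h\log(1/h)$. The operator $E=E_h^{m,n}-E_h'^{m,n}$ has norm $\ls h^\gamma$. By \eqref{f1}, it equals $\chi_\ell E+(1-\chi_\ell)E\chi_\ell$ up to an error smaller than every power of $h$. By \eqref{chi}, its contribution to \eqref{tele} is
\[\ls h^\gamma\Big(1+\sum_{1\le l<\nu}\big(\ell^2/(lh)\big)^{d/4}\Big)\ls h^\gamma\nu^\alpha\log^2(1/h).\]
When $m=n$, there remains the contribution of $\bar\tau_h^{\otimes n}-\bar\tau_h'^{\otimes n}$. The function $\sigma=\bar\tau_h-\bar\tau'_h$ is even, $\|\hat\sigma\|_\infty\ls h^\gamma$, and the mass of $|\sigma|$ outside the ball of radius $\ell$ is smaller than every power of $h$. Bernstein's inequality, applied to the restriction of $\sigma$ to that ball, gives
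\[|\hat\sigma(k)|\ls|\hat\sigma(0)|+h^\gamma\ell^2|k|^2+h^{\gamma+1}.\]
The same bound holds for the Fourier transform of $\bar\tau_h^{\otimes n}-\bar\tau_h'^{\otimes n}$. In \eqref{tele}, that transform is multiplied by $\nu e^{-(t-h)|k|^2/2}$. Using \eqref{mass} for $\hat\sigma(0)$, we conclude that
\[\|U_t^{m,n}-U_t'^{m,n}\|\ls\big(\nu t^\alpha h^\gamma+\nu^\alpha h^\gamma\big)\log^2(1/h)+t^{\gamma+1}\ls t^\gamma\big(t^{\alpha/2}+\nu^{\alpha-\gamma}\big)\log^2(1/t).\]
Since $\alpha(\gamma-\alpha)/2\ge1/256$, \eqref{order} holds with the exponent $\gamma+1/300$.
\end{proof}

\subsection{Taking the limit by duality}
For coloured functions, put
\[(f,g)=\sum_{c\cap c'\ne\emptyset}\la f^c,g^{c'}\ra,\qquad\Phi_t(f,g)=\E_fe^{-(u_t,g)}.\]
Then $(u_t,g)=\sum_c\la u_t^{[c]},g^c\ra$, where $u^{[c]}$ is the density of the union of the populations $i\in c$. Such a union is itself a population, to which Lemma \ref{mom} applies. By inclusion--exclusion the $u_t^{[c]}$ determine $u_t$, so $\Phi_t(f,\cdot)$ determines the law of $u_t$.

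Sample independent coloured sets with densities $f$ at time $0$ and $g$ at time $t$. The probability that no open path joins two sites with intersecting colours is symmetric in $f$ and $g$, by time reversal. It equals $\Phi_t(f,g)+O(\|g\|_\infty/N)$. Hence
\begin{equation}\label{dual}
|\Phi_t(f,g)-\Phi_t(g,f)|\ls(\|f\|_\infty+\|g\|_\infty)/N .
\end{equation}

\begin{lemma}\label{same}
Let $\cS,\cS'$ be regular with $\vartheta=0$. Let $f_j,f'_j$ be admissible along them, with the same limit $\mu$. Then $\Phi_t(f_j,g)-\Phi'_t(f_j',g)\to0$, for all $t>0$ and all Lipschitz $g\ge0$ with compact support.
\end{lemma}
\begin{proof}
We write $\varlimsup$ for $\limsup_{\delta\to0}\limsup_{j\to\infty}$. Below, $h$ and $\eta$ are negative powers of $2$.

{\sc Step 1}. Let $u$ and $v$ be the densities of two independent coloured sets, $u$ on the lattice of $\cS$ and $v$ on any lattice with $N\to\infty$. Assume that for some $\kappa$, each moment of $|u|_\kappa$ and $|v|_\kappa$ is bounded in $j$, as well as each norm $\|\E u^{\otimes n}\|_2$ and $\|\E v^{\otimes n}\|_2$. We claim that
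\begin{equation}\label{onestep}
\varlimsup\big|\E\Phi_h(u,p_\delta v)-\E\Phi'_h(p_\delta u,p_\delta v)\big|\ls h^2 .
\end{equation}
For fixed $\delta$, $\|p_\delta u\|_\infty$ and $\|p_\delta v\|_\infty$ have bounded moments. We may thus ignore the event on which $p_\delta u$ exceeds $N'_j$, and all the terms which contain one of these norms divided by $N_j$ or $N'_j$. For every operator $B$ and every even $p$, independence gives
\begin{equation}\label{tensor}
\E\la u^{\otimes m},Bv^{\otimes n}\ra^p=\la\E u^{\otimes mp},B^{\otimes p}\,\E v^{\otimes np}\ra\ls\|B\|^p .
\end{equation}
Given $(u,v)$, let $S=(u_h,p_\delta v)$ under $\P_u$, and $S'=(u'_h,p_\delta v)$ under $\P'_{p_\delta u}$. Put $S_0=(u,\tau_hp_\delta v)$ and $S_0'=(p_\delta u,\tau'_hp_\delta v)$. We apply \eqref{m2} to $S$ and to $S'$. In both cases $I$ has bounded moments by \eqref{tensor}, $[g]_h\ls h^\kappa|v|_\kappa$, and $[f]_h\ls h^\kappa|u|_\kappa$. So $S-S_0$ and $S'-S'_0$ are $O(h^{\kappa/2})$ in every $L^p$. By \eqref{tensor}, \eqref{order} and \eqref{f2}, the same is true of $S_0-S_0'$ after taking $\varlimsup$.

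Take an even $p\ge4/\kappa$, and expand the exponential around $S_0$. There are bounded functions $c_n$ on $\R_+$ such that
\[e^{-S}-e^{-S'}=\sum_{n<p}c_n(S_0)(S^n-S'^n)+O\big(|S-S_0|^p+|S'-S_0|^p\big).\]
The last term contributes $O(h^2)$. Define $\tilde v$ by $(\cdot,v)=\la\cdot,\tilde v\ra$. By \eqref{tr1}, the conditional mean of $S^n-S'^n$ given $(u,v)$ is
\[\sum_{m\le M}\big\la u^{\otimes m},\big(U_h^{m,n}-p_\delta^{\otimes m}U_h'^{m,n}\big)(p_\delta\tilde v)^{\otimes n}\big\ra\]
plus a remainder, which is $O(h^{\alpha(M+1-n)})$ in $L^1$ by \eqref{op} and \eqref{tensor}. Take $M$ large. Then \eqref{tensor}, \eqref{order} and \eqref{f2} prove \eqref{onestep}.

{\sc Step 2}. By \eqref{holder} and \eqref{m3}, we may assume that $t$ is a dyadic rational. Let $(u_s)$ have law $\P_{f_j}$, and let $(v_r)$ be independent of it, with law $\P'_g$. Put
\[\Psi(s,r)=\E\exp\big(-(u_s,p_\delta v_r)\big).\]
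Fix $\eta<t$. By Lemma \ref{mom}, the assumptions of Step 1 hold for $(u_s,v_r)$, uniformly in $s\in[\eta,t]$ and $r\in[0,t]$. The Markov property gives
\[\Psi(s+h,r)=\E\Phi_h(u_s,p_\delta v_r),\qquad\Psi(s,r+h)=\E\Phi'_h(v_r,p_\delta u_s).\]
Apply \eqref{onestep} to the first expression. Apply it also to the second, with both sequences equal to $\cS'$. By \eqref{dual}, $\varlimsup|\Psi(s+h,r)-\Psi(s,r+h)|\le C_\eta h^2$. Sum $O(1/h)$ such terms and let $h\to0$. The rounding of times is harmless by \eqref{holder}, and we obtain
\[\varlimsup|\Psi(t,0)-\Psi(\eta,t-\eta)|=0 .\]
Moreover $\varlimsup|\Psi(t,0)-\Phi_t(f_j,g)|=0$, by the law of large numbers for $v_0$. The same statements hold for $\Psi'$, which is defined with $\P'_{f'_j}$ in place of $\P_{f_j}$.

{\sc Step 3}. The function $\E v_{t-\eta}$ is bounded. So by \eqref{m2}, replacing $u_\eta$ by $\tau_\eta f_j$ in $\Psi(\eta,t-\eta)$ costs $O(\eta^c)$, for some $c>0$. Therefore
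\[\varlimsup|\Psi(\eta,t-\eta)-\Psi'(\eta,t-\eta)|\ls\eta^c+\|\bar\tau_\eta-\bar\tau'_\eta\|_1 .\]
By \eqref{loop}, $\bar\tau_\eta-\bar\tau'_\eta$ equals $(\bar\tau_{\eta/2}-\bar\tau'_{\eta/2})*(\bar\tau_{\eta/2}+\bar\tau'_{\eta/2})$ up to $O(\eta^{2\alpha})$ in $L^1$. This convolution has $L^2$ norm $\ls\eta^{2-d/4}$ by \eqref{order}, and its mass outside the unit ball tends to $0$ with $\eta$. It remains to let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pop}.]
We first show that $\vartheta=0$ for two regular sequences with $\theta=\theta'=0$, passing to subsequences when needed. By Lemma \ref{shift} with $s=t$, adding $\Delta$ to $\theta'$ subtracts $\Delta$ from $\vartheta$. So Lemma \ref{same} applies once $\theta'$ is replaced by $\vartheta$. By \eqref{m1} and \eqref{mean}, used with $\eps f$ and $\eps\to0$, the limiting laws determine $\bar a$. Hence, along $\cS'$, $\max_{t\le1}a(t)$ tends to $2$ for both parameters $0$ and $\vartheta$. For the smaller of the two, the maximum is attained at a time bounded away from $0$, by Proposition \ref{gauss}. Lemma \ref{shift} then gives
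\[2\le2e^{-|\vartheta|s}+C|\vartheta|s^{1+\alpha}\]
for all small $s$, which forces $\vartheta=0$. By Lemma \ref{shift} again, $\vartheta=0$ whenever $\theta=\theta'$.

The random measures $u_t$ are tight, since $\E u_t\ls q_tf_N$. By Lemma \ref{same}, they converge in law to a limit which depends only on $\theta$ and $\mu$. Each $\mu\in\mathcal M$ is the limit of the admissible sequence $p_{1/N}\mu$. A diagonal argument shows that the limiting law is continuous on each set $\{|\mu|_\kappa\le C\}$, hence measurable in $\mu$. By \eqref{m3} and Skorohod's representation, $u_t$ is, along subsequences, almost surely admissible. The Markov property and an induction on the number of times complete the proof.
\end{proof}

\section{Convergence of the height process}

We return to the setting of Subsection \ref{sec:H}. The position $W^N$ jumps when the exploration passes from one tree to the next. We therefore consider $\Xi^N=(H^N,H^NW^N)$. Finite measures are equipped with the bounded Lipschitz distance.

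\subsection{Tightness}
\begin{lemma}\label{space}
With a probability which tends to $1$ as $\eta\to0$, uniformly in $N\ge1/\eta$, no ancestral line moves by more than $C\eta^{1/3}$ during a time $\eta$.
\end{lemma}
\begin{proof}
Let $h=2^i/N$ and $t\in h\Z_+$. Count the points $(y,t+h)$ which are reached from an individual $(x,t)$ with $|y-x|>h^{1/3}$, and which are connected to level $t+2h$. By Proposition \ref{gauss} and Lemma \ref{surv}, their mean number is $\ls h^{-1}\exp(-ch^{-1/3})$. The sum of these bounds over $t\le T$ and $h\le\eta$ tends to $0$ with $\eta$.

Suppose that there is no such point. Consider an ancestral line on $[s,t]$, with $t-s\le\eta$. Cover $[s,t-1/N]$ by the maximal intervals of the above form which are contained in it and whose distance to $t$ is at least their length. There are boundedly many intervals of each length $h$, and the line moves by at most $h^{1/3}$ across each of them. The last step is $O(N^{-1/2})$.
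\end{proof}

\begin{proposition}\label{tightH}
The sequence $(\Xi^N,\zeta^N)$ is tight, and the limit points of $\Xi^N$ are continuous.
\end{proposition}
\begin{proof}
We have $\E\zeta^N\ls1$. Fix $\eps,m>0$, and consider a level $s$ in the middle third of $[j\eps,(j+1)\eps]$. Divide generation $s$ into families, according to the ancestor at level $j\eps$. By Lemma \ref{surv}, the mean number of nonempty families is $\ls1/\eps$. Call $s$ \emph{bad} if, in some family, one of the $\lceil mN\rceil$ leftmost or $\lceil mN\rceil$ rightmost members has a descendant at level $(j+1)\eps$. By Lemma \ref{surv} again, this has probability $\ls m/\eps^2$. So with probability $1-O(m/\eps^3)$, for every $j$ at most half of these levels are bad.

Assume this, and put $\delta=m\eps/7$. Let $y$ be an individual whose height lies in $[(j+1)\eps,(j+2)\eps)$, and let $z$ be its ancestor at level $j\eps$. At each of the above levels which is not bad, $z$ has at least $mN$ descendants on each side of the ancestral line of $y$. Hence the $\delta N^2$ individuals which precede $y$, and the $\delta N^2$ which follow it, all descend from $z$.

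Thus two individuals whose indices differ by at most $\delta N^2$ are either both below level $\eps$, or both within time $2\eps$ of a common ancestor. The first and the last $\delta N^2$ individuals are below level $\eps$. We conclude with Lemma \ref{space}, which also shows that $\sup_s|W_s^N|$ is tight.
\end{proof}

\begin{proposition}\label{tightL}
The sequence $L^N$ is tight for the uniform convergence on $\R_+\times[0,T]$, and its limit points are continuous.
\end{proposition}
\begin{proof}
By Lemma \ref{space}, it suffices to consider $\la L^N,\varphi\ra$, with $\varphi\ge0$ bounded and Lipschitz. If $L^N_s(t)$ is carried by the first $k$ individuals of generation $t$, then $L^N_s(t+h)$ lies between the progeny of the first $k-1$ individuals and that of the first $k$. For each $k$, \eqref{left} allows us to apply \eqref{holder} with $\kappa=1/4$, conditionally on the past up to time $t$. We do so for $k=|\xi_t|$ and for the multiples $k$ of $\lceil Nh^{1/8}\rceil$, and we use monotonicity in between. With \eqref{m3}, this gives
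\[\E\sup_s|\la L_s^N(t+h)-L^N_s(t),\varphi\ra|^p\ls h^{p/8},\qquad t,h\in\T .\]
Kolmogorov's criterion yields a modulus of continuity in $t$ which is uniform in $s$. The function $t\mapsto\la L^N_{s+\delta}(t)-L^N_s(t),\varphi\ra$ is nonnegative, has at most twice that modulus, and has integral $O(\delta+N^{-2})$. It is therefore uniformly small when $\delta$ is small.
\end{proof}

\subsection{The order of a Poissonian sample}
Fix $\beta>0$. Mark the points of $V\times(\T\cap[0,T])$ independently, with probability $\beta/N^2$. The mean number of marks which can be reached from a given point is $\ls1/N$. Let $\mathcal Z^N$ be the list of the times and sites of the marked individuals, in depth-first order. Our aim is to prove that $\mathcal Z^N$ converges.

Fix $h>0$. The \emph{$k$-th slab} is the time interval $[kh,(k+1)h]$. Outside an event whose probability tends to $0$ as $N\to\infty$, no marked individual lives at a time $kh$, and none leads to another mark. We assume this from now on. Let $S_k$ be the set of the individuals at time $kh$ which lead to a mark by an open path.

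We define a finite oriented graph $\mathcal G$. Its vertices are a root, the points of the sets $S_k$, and the marked individuals. The successors of the root are the points of $S_0$. The successors of $z\in S_k$ are the points of $S_{k+1}$, and the marks of the $k$-th slab, which can be reached from $z$. Any choice of an order on the successors of each vertex orders the marks, through their lexicographically least paths in $\mathcal G$. Let $\mathcal Z^{N,h}$ be the list obtained when these orders are independent and uniform, given $\mathcal G$.

\begin{lemma}\label{coarse}
There is a coupling such that $\limsup_N\P(\mathcal Z^N\ne\mathcal Z^{N,h})\ls h^\alpha$.
\end{lemma}
\begin{proof}
{\sc Step 1}. The least open paths from a vertex of $\mathcal G$ induce an order on its successors. Call $z\in S_k$ \emph{simple} if it has exactly two successors $z_1,z_2$, and if there are a point $v$ and two distinct bonds $e_1,e_2$ leaving $v$ such that
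\begin{itemize}
\item every open path from $z$ to $z_i$ uses $e_i$, for $i=1,2$;
\item no other point of $S_k$ leads to $v$.
\end{itemize}
The induced order of $z_1,z_2$ is then that of $e_1,e_2$. Distinct simple vertices have distinct points $v$. So, given the bonds, the marks and $\xi_0$, the induced orders at the root and at the simple vertices are independent and uniform. We keep them, and we draw new independent uniform orders at the other vertices. This realizes $\mathcal Z^{N,h}$.

{\sc Step 2}. Call an individual $v$ a \emph{fork} if it leads to two distinct marks by open paths which meet only at $v$. Suppose that the following holds:
\begin{equation}\label{good}
\text{every $z\in S_k$ which leads to a fork at a time in $[kh,(k+1)h)$ is simple.}
\end{equation}
We claim that $\mathcal Z^N=\mathcal Z^{N,h}$. Fix two marked individuals $y,y'$. For a point $z$ which leads to $\{y,y'\}$, let $e(z)$ be the end of the least open path from $z$ to that set. Define $e'(z)$ in the same way in $\mathcal G$, with the orders of Step 1. The values of $e$ and $e'$ at the root tell which of $y,y'$ comes first in each list. We prove that $e=e'$ on $\mathcal G$ by backward induction.

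Let $z'$ be the first successor of $z$ which leads to $\{y,y'\}$, so that $e'(z)=e'(z')=e(z')$. If $z$ is simple or is the root, its order is the induced one, and $e(z')=e(z)$. Otherwise, with $z\in S_k$, let $v$ be the last point common to all the open paths from $z$ to $\{y,y'\}$. If $v$ is a mark, then $e(z')=v=e(z)$. If not, $v$ is a fork by Menger's theorem, and by \eqref{good} its time is at least $(k+1)h$. All the paths from $z'$ to $\{y,y'\}$ then pass through $v$, and $e(z')=e(v)=e(z)$.

{\sc Step 3}. Let $v$ be a fork at a time $t\in[kh,(k+1)h)$. Let $\cY$ be a tree made of an open path from $\xi_0$ to $v$ and of two disjoint branches from $v$ to marks. Suppose that both marks lie above the $k$-th slab. In that slab, $\cY$ consists of three segments: one from a point $z\in S_k$ to $v$, and two from $v$ to points $z_1,z_2\in S_{k+1}$.

A \emph{bypass} is an open path of positive length with no bond and no inner point in $\cY$, which starts in $\cY$ or in $\xi_0$, and ends in $\cY$ or at a mark. Call it \emph{harmful} if one of its ends lies on the three segments, unless both its ends are interior points of the same segment. Any open path from $\xi_0$ to a mark is a concatenation of bypasses and of bonds of $\cY$. Suppose that no bypass is harmful. Then such a path, if it meets the three segments, passes through $z$ and $v$, follows the first bond of one of the two branches, and passes through the point $z_i$ of that branch. So $z$ is the only point of $S_k$ which leads to $v$, and it is simple.

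{\sc Step 4}. We bound the probability that \eqref{good} fails by a union bound and the BK inequality. The mean number of individuals $v$ is $\ls N^2$, and each branch costs $O(1/N)$. So the trees $\cY$ have total weight $O(1)$, and this remains true with $q$ in place of $\tau$. Those with a mark in the slab of $v$ have weight $O(h)$. A harmful bypass is of one of the following three kinds.

(i) One of its ends is not in $\cY$. Summing over that end, which is a new mark or a new initial individual, gives $O(1/N)$, because $f$ is bounded. Summing over the site of the other end restores a line of $\cY$, and the time of that end takes $O(Nh)$ values. The total weight is $O(h)$.

(ii) Both ends are in $\cY$, at times $s<s'$, and $[s,s']$ contains one of the times $kh$, $t$, $(k+1)h$. Then $s$ or $s'$ is within $h$ of that time. We bound the probability of the bypass by $CN^{-2}(s'-s)^{-d/2}$, and we sum over the sites of its ends. The total weight is
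\[\ls N^{-2}\sum_{0\le r\le h}\ \sum_{0\le r'\le T}\big((r+1/N)(r'+1/N)\big)^{-d/4}\ls h^\alpha .\]

(iii) It goes from one branch at time $t+r$ to the other at time $t+r'$, with $0<r<r'<h$. We sum over the two marks. We bound the probability of the part of the second branch below time $t+r'$ by $CN^{-2}r'^{-d/2}$, and we then sum over the ends of the bypass. The total weight is $\ls N^{-2}\sum_{0<r<r'<h}r'^{-d/2}\ls h^{2\alpha}$.
\end{proof}

\begin{proposition}\label{sample}
The list $\mathcal Z^N$ converges in law, to a limit which does not depend on $\rho$.
\end{proposition}
\begin{proof}
The lists are tight by Proposition \ref{tightH} and Lemma \ref{space}. Fix $h$. Partition $\R^d$ into boxes, namely finitely many cubes of diameter at most $\eps$ and the complement of their union. Cut each slab into intervals of length at most $\eps$. Consider a word $(R_0,\dots,R_k)$ of boxes, one more box $R$, and an interval $I$ of the $k$-th slab. Associate with them the event that some open path from $\xi_0$ visits $R_i$ at time $ih$ for all $i\le k$, and ends at a mark in $R\times I$.

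{\sc Step 1}. The joint law of these finitely many events converges, to a limit which does not depend on $\rho$. Indeed, to each word there corresponds a population in the $k$-th slab, made of the points reached by the paths which follow that word. It starts from the restriction to $R_k$ of the population of the word $(R_0,\dots,R_{k-1})$. Since $\E u_t$ is bounded, the limiting measures do not charge the boundaries of the boxes. By \eqref{m3}, we can apply Proposition \ref{pop} slab after slab, and all these coloured populations converge jointly.

Given the bonds and $\xi_0$, the probability that none of the events of a given family occurs is $(1-\beta/N^2)^{N^2A}$. Here $A$ is a finite sum of terms $N^{-1}\sum_{t\in I}\la u_t^{[c]},\1_R\ra$, with one set $c$ of words for each pair $(R,I)$. By \eqref{holder}, $A$ converges in law. The claim follows by inclusion--exclusion.

{\sc Step 2}. Put $G(x)=1+N^{-1}\sum_{0<s\le T}q_{2s}(x)$, so that $G(x)\ls|x|^{-d/3}$ for $0<|x|\le1$. Two paths are either disjoint or not, and the BK inequality gives, at time $kh$ and for $x\ne0$,
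\[\sum_z\P(z,z+x\in\xi_{kh})\ls G(x),\qquad\P(z\text{ and }z+x\text{ both lead to marks})\ls N^{-2}G(x).\]
These two events are independent. So the mean number of pairs of points of $S_k$ within distance $\eps$ is
\[\ls N^{-2}\sum_{0<|x|\le\eps}G(x)^2\ls\eps^{d/3}.\]
By \eqref{m1}, the mean number of pairs of marked individuals in a same interval $I$ is $\ls\eps$.

Choose $\eps$ small, and the union of the cubes large. Then, with probability as close to $1$ as we wish, no vertex of $\mathcal G$ is in the unbounded box, each box contains at most one point of each $S_k$, and each set $R\times I$ contains at most one marked individual. On that event the graph $\mathcal G$, with each vertex labelled by its box and interval, is a fixed function of the events of Step 1. Hence the limit points of the law of $\mathcal Z^{N,h}$, for all choices of $\rho$, are arbitrarily close to each other, so they coincide. It remains to let $h\to0$ in Lemma \ref{coarse}.
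\end{proof}

\subsection{The main results}
\begin{theorem}\label{main}
Let $d\in\{1,2,3\}$, $\theta\in\R$, $T>0$, and let $f\ge0$, $f\neq0$, be continuous with compact support. Let $\lambda$ be given by \eqref{lambda}. Then, as $N\to\infty$,
\[(H^N,H^NW^N,L^N)\Longrightarrow(H,HW,L)\]
for the topology of uniform convergence. The limit is continuous, $W$ being defined on $\{H>0\}$, and its law does not depend on $\rho$. The field $L$ is the local time of $(H,W)$: for each continuous $\varphi$ with compact support in $(0,T]\times\R^d$,
\begin{equation}\label{occ}
\int_0^s\varphi(H_r,W_r)\,dr=\int_0^T\la L_s(t),\varphi(t,\cdot)\ra\,dt,\qquad s\ge0 .
\end{equation}
\end{theorem}
\begin{proof}
By Propositions \ref{tightH} and \ref{tightL}, it suffices to identify a limit point $(\Xi,\zeta,L)$. Formula \eqref{occ} is the limit of its discrete analogue. Since $L$ is continuous, it is a function of $\Xi$.

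Given the forest, the indices of the marked individuals form a Bernoulli sample with parameter $\beta/N^2$. Let $s_1<s_2<\cdots$ be a Poisson process of rate $\beta$, independent of $(\Xi,\zeta)$. Then $(\Xi_{s_i})_{i\ge1}$ is obtained, in law, from the limit of $\mathcal Z^N$, by mapping each $(t,y)$ to $(t,ty)$ and completing the list with zeros. By Proposition \ref{sample}, its law depends neither on the subsequence nor on $\rho$. As $\beta\to\infty$, the process $s\mapsto\Xi_{s_{1+[\beta s]}}$ converges to $\Xi$ uniformly, in probability. This determines the law of $\Xi$.
\end{proof}

\begin{theorem}\label{RK}
Let $0\le t<T$, $x>0$ and $S=\inf\{s:\la L_s(t),1\ra>x\}\in[0,\infty]$. Then $L_S(t)\in\mathcal M$ a.s., and given $L_S(t)$, the process $(L_S(t+r),\ 0\le r\le T-t)$ has the law $\mathbf P^\theta_{L_S(t)}$. For continuous $f,g\ge0$ with compact support, the laws $\mathbf P^\theta$ satisfy
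\begin{gather}
\mathbf E^\theta_f\,e^{-\la X_r,g\ra}=\mathbf E^\theta_g\,e^{-\la X_r,f\ra},\label{sd}\\
\mathbf E^\theta_f\la X_r,1\ra=\bar a(r)\la f,1\ra-\frac r2\int f^2+o(r)\qquad\text{as }r\to0.\label{exp}
\end{gather}
Here $\bar a(r)-1$ is of exact order $r\log(1/r)$ if $d=2$, and $\sqrt r$ if $d=3$.
\end{theorem}
\begin{proof}
Let $X^{N,x}_r$ be the measure formed at time $t+r$ by the descendants of the first $[Nx]$ individuals of generation $t$, or of all of them if there are fewer. Take a joint limit point of $L^N$ and of these processes, for the given $x$ and for all rational values. By \eqref{left}, \eqref{m3} and Proposition \ref{pop}, $X_0^x\in\mathcal M$, and given $X^x_0$ the process $X^x$ has the law $\mathbf P^\theta_{X_0^x}$.

Let $x'<x<x''$, with $x',x''$ rational. The first observation in the proof of Proposition \ref{tightL} gives $X_r^{x'}\le L_S(t+r)\le X_r^{x''}$. The measure $X^x_r$ lies between the same bounds, and $\E\la X_r^{x''}-X_r^{x'},1\ra\ls x''-x'$. Hence $L_S(t+\cdot)=X^x$ a.s.

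Formula \eqref{sd} is the limit of \eqref{dual}. Since $\Theta^{1,2}_r\ls Y_r[q]$ and $f$ is uniformly continuous with compact support, $\la f^{\otimes2},\Theta_r^{2,1}1\ra=w(r)\int f^2+o(r)$. So \eqref{exp} follows from \eqref{mean} and Lemma \ref{three}. The last assertion follows from Corollary \ref{ren}.
\end{proof}

The quadratic term in \eqref{exp} shows that the local competition survives in the limit, and that $X$ does not have the branching property. For $d=2,3$, we have $(\bar a(r)-1)/r\to\infty$ as $r\to0$. This is the sense in which the growth rate in \eqref{spde} is infinite.

\section{Appendix}
\subsection{The random walk}
There are $c,C_0>0$ such that, for large $N$, $k\in[-\pi N^{2/d},\pi N^{2/d}]^d$, $z\in\R^d$ and $t>0$,
\begin{equation}\label{rw}
|\hat D(k)|\le1-c\Big(1\wedge\frac{|k|^2}N\Big),\qquad\sum_xD(x)e^{z\cdot x}\le e^{C_0|z|^2/N},\qquad p_t^N\le C_0t^{-d/2}.
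\end{equation}
Moreover $p^N_t\to p_t$ uniformly and in $L^1$, locally uniformly in $t>0$. Indeed, after a dilation by $\sqrt N$, the step function $p^N_{1/N}$ is bounded, has bounded support, and tends to $\rho$ in $L^1$. On the dual torus, the Fourier transform of $p^N_{1/N}$ is $\hat D$ times a factor in $[(2/\pi)^d,1]$. Taylor's formula and the Riemann--Lebesgue lemma give the first bound. The second one is Hoeffding's lemma. The remaining assertions follow by Fourier inversion and Scheff\'e's lemma. By \eqref{rw} and the Cauchy--Schwarz inequality, $\|p_t^N\|_2^2$ is of exact order $t^{-d/2}$.

\subsection{Classical inequalities}
\emph{The Harris and BK inequalities} \cite[Chapter 2]{Gr}. For increasing events $B_i$ which depend on finitely many independent bonds,
\[\P(\text{the $B_i$ occur on disjoint sets of bonds})\le\prod_i\P(B_i)\le\P\Big(\bigcap_iB_i\Big).\]

\emph{Schur's test.} A kernel $B$ satisfies $\|B\|^2\le\sup_x\int|B(x;y)|dy\cdot\sup_y\int|B(x;y)|dx$.

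\emph{Rosenthal's inequality} \cite[Theorem 21.1]{Bu}. For martingale differences $d_i$ and $p\ge2$,
\[\E\Big|\sum_id_i\Big|^p\le C_p\,\E\Big(\sum_i\E[d_i^2\mid\mathcal F_{i-1}]\Big)^{p/2}+C_p\sum_i\E|d_i|^p .\]

\emph{Bernstein's inequality.} If $\sigma\in L^1$ is supported in the ball of radius $\ell$, the second derivative of $\hat\sigma$ in any unit direction is bounded by $\ell^2\|\hat\sigma\|_\infty$.

\emph{Menger's theorem.} Let $v$ be a vertex of a finite oriented graph, and let $B$ be a set of other vertices to which $v$ leads. If no vertex other than $v$ lies on all the paths from $v$ to $B$, then two of these paths meet only at $v$.

\end{document}
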